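\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[T1]{fontenc}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\D}{\mathcal{D}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{rem}{Remark}[section]
\newtheorem{Step}{Step}[section]

\begin{document}
\title[Convergence of the Moser-Trudinger flow]{Convergence of the Moser-Trudinger flow at arbitrary energy}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
On a closed surface we consider the two heat flows of Lamm, Robert and Struwe for the Moser-Trudinger functional, which preserve respectively the volume $\int e^{u^2}$ and the energy $\|u\|^2_{H^1}$. For positive data of arbitrary energy, we prove that the first flow either converges smoothly to a critical point, or tends weakly to zero while its energy decreases to a positive multiple of $4\pi$. Both cases occur on every surface, and the second one is impossible below an explicit volume. For the second flow, at any energy outside $4\pi\N$, every flow line of bounded volume converges. The main tool is a \L ojasiewicz inequality which holds in the presence of any number of bubbles.
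\end{abstract}

\maketitle

\section*{Introduction}
Let $(\Sigma,g)$ be a smooth, closed, connected surface and let $h$ be a smooth positive function on it. Taking the Laplacian with its nonnegative sign, we set $P=\Delta_g+h$ and
$$\|u\|^2=\int_\Sigma\left(|\nabla u|^2+hu^2\right)dv_g,\qquad V(u)=\int_\Sigma e^{u^2}dv_g .$$
We call $\|u\|^2$ the \emph{energy} and $V(u)$ the \emph{volume} of $u\in H^1=H^1(\Sigma)$. A positive weight $f$ in $V$, as in \cite{DMMT}, is absorbed by a conformal change of $g$. The Moser-Trudinger inequality \cite{Moser,Li} reads
\begin{equation}\tag{$MT$}\label{MT}
\sup_{\|u\|^2=\beta}V(u)<\infty\quad\Longleftrightarrow\quad\beta\le4\pi ,
\end{equation}
and the positive critical points of $V$ on the spheres $\{\|u\|^2=\beta\}$ are the solutions of
\begin{equation}\label{EL}
Pu=\lambda ue^{u^2},\qquad u>0,\quad\lambda>0 .
\end{equation}

De Marchis, Malchiodi, Martinazzi and Thizy \cite{DMMT} proved that \eqref{EL} has a solution of every energy $\beta>0$, and that solutions of bounded energy can lose compactness only at the levels $4\pi N$, $N\in\N^\star=\{1,2,\dots\}$. For planar domains see \cite{Druet,DT,MMT,HWZ}. These compactness results concern exact solutions, and they fail for Palais-Smale sequences, which can concentrate at any energy above $4\pi$ \cite{CT}. For this reason critical points of large energy have been reached through subcritical approximations or degree theory; see the discussion in \cite[Section 2]{MMT}. We ask here whether the functional itself has a well-behaved gradient flow.

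The natural candidate was introduced by Lamm, Robert and Struwe \cite{LRS}:
\begin{equation}\label{Flow}
e^{u^2}\partial_tu=-Pu+\lambda(t)\,ue^{u^2},\qquad u>0 ,
\end{equation}
where $\lambda(t)$ is given by one of the two formulas
\begin{equation}\label{Lambda}
\mathrm{(V)}\quad\lambda=\frac{\|u\|^2}{\int_\Sigma u^2e^{u^2}dv_g},\qquad\qquad
\mathrm{(E)}\quad\lambda=\frac{\int_\Sigma e^{-u^2}(Pu)^2dv_g}{\|u\|^2}.
\end{equation}
The flow (V) preserves the volume and decreases the energy. The flow (E) preserves the energy and increases the volume. On planar domains it is shown in \cite{LRS} that, along \emph{some sequence} of times, $u$ converges weakly to a stationary solution $u_\infty$ and the energy tends to
\begin{equation}\label{Weak}
\|u_\infty\|^2+4\pi N,\qquad N\ge0 .
\end{equation}
Zhu \cite{Zhu} obtained an energy identity of this type on closed surfaces. The flow (E) was used in \cite{LRS} to find critical points for $\beta$ slightly above $4\pi$. At larger energies \eqref{Weak} leaves room for bubbling on top of a nonzero $u_\infty$, and it does not say that the limit is unique. To our knowledge both questions have remained open. We settle them on closed surfaces, for all smooth positive initial data.

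\begin{thm}\label{ThmV}
Every solution of the flow \emph{(V)} is global, and exactly one of the following holds as $t\to\infty$.
\begin{itemize}
\item[(i)] $u(t)$ converges in $C^\infty$ to a solution of \eqref{EL}.
\item[(ii)] $u(t)\rightharpoonup0$ in $H^1$, $\max u(t)\to\infty$, $\lambda(t)\to0$, and $\|u(t)\|^2$ decreases to $4\pi N$ for some $N\in\N^\star$.
\end{itemize}
\end{thm}

\begin{thm}\label{ThmE}
Let $u$ be a maximal solution of the flow \emph{(E)}, of energy $\beta>0$, along which $V$ is bounded. Then $u$ is global. If $\beta\notin4\pi\N^\star$, then $u(t)$ converges in $C^\infty$ to a solution of \eqref{EL}. If $\beta\in4\pi\N^\star$, either the same holds or $u(t)\rightharpoonup0$ in $H^1$.
\end{thm}

So the two terms in \eqref{Weak} are never both present. In Bahri's language \cite{Bahri}, critical points at infinity occur only at the levels $4\pi N$, and at all other energies the Palais-Smale condition holds along flow lines.

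Both cases of Theorem \ref{ThmV} occur on every surface. Write the Green's function of $P$ as
\begin{equation}\label{Green}
G(x,y)=\frac1{4\pi}\Big(\ln\frac1{d(x,y)^2}+H(x,y)\Big),
\end{equation}
let $H(x)=H(x,x)$, and set
$$V_-=|\Sigma|+\pi e^{1+\min H(x)},\qquad V_+=\max\Big\{|\Sigma|+\pi e^{1+\max H(x)},\ \sup_{\|u\|^2\le4\pi}V(u)\Big\}.$$
The first number in the definition of $V_+$ is the Carleson-Chang level \cite{CC,Li}.

\begin{thm}\label{ThmThreshold}
Consider the flow \emph{(V)} with volume $V_0$.
\begin{itemize}
\item[(a)] If $V_0<V_-$, the flow converges for all initial data, whatever their energy.
\item[(b)] If $V_0>V_+$, there is $\kappa>0$ such that all data of volume $V_0$ and energy less than $4\pi+\kappa$ lead to case \emph{(ii)} with $N=1$. Such data exist.
\end{itemize}
\end{thm}

The method also applies in the original setting of \cite{LRS}, under an assumption which keeps the bubbles away from the boundary.

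\begin{thm}\label{ThmDomain}
Replace $\Sigma$ by a smooth bounded domain $\Omega\subset\R^2$, $P$ by the Dirichlet Laplacian and $H^1$ by $H^1_0(\Omega)$. Then Theorems \ref{ThmV} and \ref{ThmE} hold if $\Omega$ is convex. On an arbitrary $\Omega$ they hold for every solution which is superharmonic at some positive time.
\end{thm}

We now describe the proofs. For exact solutions, a nonzero weak limit is excluded in \cite{DT,DMMT} by comparing each bubble very accurately with a radial solution. Along the flow we only know that the error in \eqref{EL} tends to zero along some sequence of times, with no rate, so this route is closed. Instead we allow the weak limit and measure its effect on the energy.

In Section \ref{SBlow} we decompose almost solutions into a regular part and bubbles. We sort the bubbles by their heights, so that towers and clusters need no separate treatment. In Section \ref{SLoj} we show that, at fixed volume, a bubble of height $\gamma$ lying over a positive function costs \emph{less} than $4\pi$, by an amount of order $1/\gamma$. This gain has the sign needed to extend the \L ojasiewicz-Simon inequality \cite{Simon} to bubbling configurations. Section \ref{SZero} computes the energy when the weak limit vanishes. In Section \ref{SFlow} we deduce that a flow line which does not tend weakly to zero has finite length. Bubbles over a nonzero limit carry vanishing volume, so a further argument is needed to show that finite length prevents blow-up. Section \ref{SDom} treats the boundary.

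The idea of combining a favorable sign in the energy of the bubbles with a \L ojasiewicz inequality is due to Brendle \cite{Brendle}, for the Yamabe flow, where the sign comes from the positive mass theorem. See also \cite{MRS} for such inequalities near bubble trees. Our local estimates rest on the argument of Brezis and Merle \cite{BM}. Bubbles are selected by a mass threshold, as is also done for exact solutions in \cite{HWZ}.

\begin{rem}
If $\beta>4\pi$ and $\beta\notin4\pi\N$, the volume does become unbounded on some flow lines of \emph{(E)}. Indeed $V$ is bounded on the set of solutions of energy $\beta$, which is compact by \cite{DMMT}, and by \eqref{MT} one can start above this bound.
\end{rem}

\begin{rem}
We do not know whether $V_-$ is optimal, whether the last alternative of Theorem \ref{ThmE} occurs, or whether the assumption in Theorem \ref{ThmDomain} can be removed. We also do not prove that the concentration points converge in case \emph{(ii)}.
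\end{rem}

\section*{Preliminaries}
We omit $dv_g$ from integrals, write $a\approx b$ if $ca\le b\le Ca$, and denote by $u_{x,r}$ the mean of $u$ on the ball $B_r(x)$. The function $G$ is positive and symmetric, and $H$ in \eqref{Green} is Lipschitz. For a measure $\nu$ we put $G\nu=\int G(\cdot,y)d\nu(y)$, so that $\|G\nu\|_{L^q}\le C_q|\nu|(\Sigma)$ for $q<\infty$. Also $G$ maps $L^{4/3}$ to $W^{2,4/3}$, which embeds in $C^{1/2}$ and compactly in $H^1$.

For $r\le1/2$ let $G_{x,r}$ be the mean of $G(y,\cdot)$ over $y\in B_r(x)$. Then
\begin{equation}\label{Gmean}
G_{x,r}=\frac1{2\pi}\ln\frac1{\max\{r,d(x,\cdot)\}}+O(1),\qquad \|G_{x,r}\|^2\le C\ln\frac1r .
\end{equation}
Since $u_{x,r}$ is the scalar product of $u$ and $G_{x,r}$, it follows that
\begin{equation}\label{Mean}
|u_{x,r}|\le C\|u\|\sqrt{\ln(1/r)} .
\end{equation}
If $\omega$ is a positive measure of mass at most $1$, Jensen's inequality gives, as in \cite{BM},
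\begin{equation}\label{Jensen}
\int_{B_r(x)}\exp\Big(\int\ln^+\frac r{d(y,\xi)}\,d\omega(\xi)\Big)dv_g(y)\le Cr^2 .
\end{equation}
Besides standard linear estimates, we use two known results.

\smallskip
\noindent\emph{Classification} \cite{CL}. If $b>0$ and $W$ is a smooth solution of $\Delta W=2be^W$ on $\R^2$ with $e^W\in L^1$, then for some $w\in\R$, $s>0$, $\xi_0\in\R^2$,
\begin{equation}\label{Bubble}
W(\xi)=w-2\ln\Big(1+\frac{|\xi-\xi_0|^2}{s^2}\Big),\qquad b\int_{\R^2}e^W=4\pi .
\end{equation}

\noindent\emph{\L ojasiewicz-Simon inequality} \cite{Simon,Chill,FM}. Let $\mathcal L$ be a real analytic function on a Hilbert space, defined near a critical point $p_0$ at which its Hessian is Fredholm. Then there is $\theta\in(0,1)$ such that $|\mathcal L(p)-\mathcal L(p_0)|\le C\|\mathcal L'(p)\|^{1+\theta}$ for $p$ near $p_0$.

\section{Blow-up analysis for almost solutions}\label{SBlow}
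In Sections \ref{SBlow}--\ref{SZero} we consider a sequence of smooth positive functions $u$, of numbers $\lambda>0$ and of functions $z$ such that
\begin{equation}\label{Hyp}
\begin{gathered}
Pu=\lambda e^{u^2}(u-z),\qquad\delta^2:=\lambda\int_\Sigma z^2e^{u^2}\to0,\\
\|u\|+\lambda+V(u)+\lambda\int_\Sigma u^2e^{u^2}\le C .
\end{gathered}
\end{equation}
The index of the sequence is omitted, and we pass to subsequences freely. Define the measures
$$\sigma=\lambda e^{u^2}dv_g,\qquad\rho=u^2\sigma,\qquad\nu=(u-z)\sigma ,$$
so that $u=G\nu$. For a measurable set $S$, the Cauchy-Schwarz inequality gives
\begin{equation}\label{CS}
\begin{gathered}
\int_S|\phi z|\,d\sigma\le\delta\Big(\int_S\phi^2d\sigma\Big)^{1/2},\\
\int_S|\phi|\,d|\nu|\le\big(\rho(S)^{1/2}+\delta\big)\Big(\int_S\phi^2d\sigma\Big)^{1/2}.
\end{gathered}
\end{equation}
Moreover
\begin{equation}\label{Weight}
\int_S\phi^2d\sigma\le C\|\phi\|^2\big(\rho(S)+\lambda|S|^{1/2}\big)\qquad\text{for }\phi\in H^1 .
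\end{equation}
To see this, let $\|\phi\|=1$. The part of $S$ where $|\phi|\le u$ contributes at most $\rho(S)$. Elsewhere $\phi^2e^{u^2}\le\phi^2e^{\phi^2}$, which is bounded in $L^2$ by \eqref{MT}. If $u\ge1$ on $S$, then $\lambda|S|\le\rho(S)$, and the right-hand side of \eqref{Weight} is at most $C\|\phi\|^2\rho(S)^{1/2}$.

\begin{thm}\label{ThmDec}
Up to a subsequence, $\lambda\to\lambda_\infty$ and $u\rightharpoonup u_\infty$ in $H^1$, where $u_\infty$ is smooth, is either zero or positive, and solves $Pu_\infty=\lambda_\infty u_\infty e^{u_\infty^2}$. For some integer $N\ge0$,
\begin{equation}\label{Quant}
\|u\|^2\to\|u_\infty\|^2+4\pi N .
\end{equation}
If $N=0$, then $u\to u_\infty$ in $H^1$ and uniformly. If $N\ge1$, there are $\Gamma_1\to\infty$, points $x_i$, radii $\mu_i$ and a partition
$$\Sigma=S_0\cup\Omega_1\cup\dots\cup\Omega_N\cup S_*,\qquad S_0=\{u\le\sqrt{\Gamma_1}\},$$
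with the following properties. Here $\gamma_i=u_{x_i,\mu_i}$, $\nu_i=\nu|_{\Omega_i}$, $m_i=\nu(\Omega_i)$ and $v=G(\nu|_{S_0})$.
\begin{itemize}
\item[(a)] $e^{u^2}\mathbf 1_{S_0}$ is bounded in $L^{10}$, $v$ is bounded in $C^{1/2}$, and $v\to u_\infty$ in $H^1$ and uniformly. Moreover
$$\sigma(\Sigma\setminus S_0)\le C\Gamma_1^{-2},\qquad\|u-v\|_{L^q}\le C_q\Gamma_1^{-1},\qquad\rho(S_*)\le Ce^{-\Gamma_1}.$$
\item[(b)] $\min_i\gamma_i\approx\Gamma_1$, $\ \lambda\gamma_i^2\ge c$, $\ \lambda\gamma_i^2e^{\gamma_i^2}\mu_i^2\approx1$ and $\gamma_im_i\to4\pi$. On $\Omega_i$ we have $u\approx\gamma_i$ and $d(x_i,\cdot)\le e^{-c\gamma_i^2}$.
\item[(c)] Uniformly in $y\in\Sigma$,
$$\int_{\Omega_i}\Big(\gamma_i|u-\gamma_i|+\ln\Big(2+\frac{d(x_i,\cdot)}{\mu_i}\Big)+\ln^+\frac{\mu_i}{d(y,\cdot)}\Big)^2d\rho\le C .$$
\item[(d)] In the variable $\xi\mapsto\exp_{x_i}(\mu_i\xi)$, the function $2\gamma_i(u-\gamma_i)$ converges a.e. to some $W_i$ of the form \eqref{Bubble}, and $\nu_i/m_i$ converges in total variation to $e^{W_i}d\xi/\int e^{W_i}$.
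\end{itemize}
\end{thm}

\subsection{Separation of the heights}
We call a dyadic number $t=2^k\ge1$ \emph{heavy} if $t|\nu|(\{u>t\})>1/100$. By \eqref{CS},
$$\sum_{t=2^k}\big(t|\nu|(\{u>t\})\big)^2\le C\sum_{t=2^k}t^2\sigma(\{u>t\})\le C\rho(\Sigma),$$
so the number of heavy $t$ is bounded. If $t$ is not heavy, $\phi=\min\{(u-t)_+,t\}$ satisfies $\|\phi\|^2\le\int\phi\,d\nu\le1/100$. Then \eqref{MT} gives $|\{u>2t\}|\le Ce^{-1000t^2}$, hence
$$\int_{\{2t<u\le4t\}}e^{10u^2}\le Ce^{-800t^2}.$$
Along a subsequence we find $L\ge0$, a constant $\Lambda\ge4$, and heavy numbers $\Gamma_1,\dots,\Gamma_L$ with the following properties. Setting $\Gamma_0=1$, we have $\Gamma_l/\Gamma_{l-1}\to\infty$, and every heavy number lies in $[1,\Lambda/4]$ or in one of the intervals $[\Gamma_l/\Lambda,\Lambda\Gamma_l/4]$. Define the \emph{bands}
$$\B_l=\{\Gamma_l/\Lambda<u\le\Lambda\Gamma_l\}.$$
Summing the last estimate over the dyadic numbers which are not heavy, we get
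\begin{equation}\label{Gap}
\int_{\{u>t\}\setminus\bigcup_l\B_l}e^{10u^2}\le Ce^{-t^2}\qquad\text{for all }t\ge\Lambda .
\end{equation}

\subsection{Analysis of one band}
Fix $l$, and write $\Gamma=\Gamma_l$, $\B=\B_l$ and $t_l=\sqrt{\Gamma_{l-1}\Gamma_l}$. Split $\nu=\nu'+\nu''$, where $\nu'$ is the restriction of $\nu$ to $\{u>t_l\}$. Since $t_l^2\ge\Gamma$, \eqref{Gap} and the bound on $\rho(\Sigma)$ give
\begin{equation}\label{SigmaHigh}
\sigma(\{u>t_l\})\le C\Gamma^{-2},\qquad\sigma(\{u>t_l\}\setminus\B)=o(\Gamma^{-2}).
\end{equation}
By the Cauchy-Schwarz inequality, then,
\begin{equation}\label{Mass}
|\nu'|(\Sigma)\le\frac C\Gamma,\qquad\int_{\{u>t_l\}\setminus\B}u\,d\sigma+\int_{\{u>t_l\}}|z|\,d\sigma=o\Big(\frac1\Gamma\Big).
\end{equation}
By \eqref{Mean} we can fix $a>0$ such that, with $r_*=e^{-a\Gamma^2}$,
\begin{equation}\label{rstar}
u_{x,r}\le\Gamma/(4\Lambda)\qquad\text{for all }x\text{ and all }r\in[r_*,1/2].
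\end{equation}
The density of $\nu''$ has $L^2$ norm at most $Ce^{t_l^2/2}=e^{o(\Gamma^2)}$. Hence, on balls of radius $O(r_*)$, both the mass of $|\nu''|$ and the oscillation of $G\nu''$ are $o(1/\Gamma)$. With \eqref{Green}, \eqref{Gmean} and \eqref{Mass}, this yields for $r=O(r_*)$ and $y\in B_r(x)$
\begin{equation}\label{Osc}
|u(y)-u_{x,r}|\le\frac1{2\pi}\int\ln^+\frac r{d(y,\xi)}\,d|\nu'|(\xi)+\frac C\Gamma .
\end{equation}
Set $Q=8\Lambda^3$ and
$$\mu(x)=\sup\big\{r\le r_*:\ \Gamma|\nu'|(B_{2r}(x))\le1/Q\big\}.$$
This function is positive and continuous, and $\Gamma|\nu'|(B_{2\mu(x)}(x))=1/Q$ if $\mu(x)<r_*$. By \eqref{Osc} and \eqref{Jensen},
\begin{equation}\label{Exp}
\int_{B_r(x)}e^{Q\Gamma|u-u_{x,r}|}\le Cr^2\qquad\text{for }r\le\mu(x).
\end{equation}
We also note that, for a ball $B$ and a number $k\le\Gamma/(2\Lambda)$,
\begin{equation}\label{Small}
\int_Be^{Q\Gamma|u-k|}\le C|B|\quad\Longrightarrow\quad\rho(\B\cap B)\le C|B|e^{-\Gamma^2}.
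\end{equation}
Indeed $|\B\cap B|\le C|B|e^{-4\Lambda^2\Gamma^2}$, while the density of $\rho$ on $\B$ is at most $C\Gamma^2e^{\Lambda^2\Gamma^2}$.

In the next three steps, $x$ is a sequence of points such that
\begin{equation}\label{Minimal}
\mu:=\mu(x)<r_*\qquad\text{and}\qquad\mu(\cdot)\ge\mu\ \text{ on }B_{10r_*}(x).
\end{equation}
We put $\gamma=u_{x,\mu}$, and $B_r$ stands for $B_r(x)$.

\begin{Step}\label{St1}
We have $\Gamma/(2\Lambda)\le\gamma\le2\Lambda\Gamma$, $\ \lambda\gamma^2e^{\gamma^2}\mu^2\approx1$, $\ \lambda\gamma^2\ge c$ and $\mu=o(r_*)$. After rescaling by $\mu$, the function $2\gamma(u-\gamma)$ converges a.e. to some $W$ as in \eqref{Bubble}, and both $\gamma\nu$ and $\gamma u\sigma$ converge in $L^1_{loc}$ to $be^Wd\xi$.
\end{Step}

\begin{proof}
Fix $R\ge1$. By \eqref{Gmean} and \eqref{Mass}, the mean of $u$ on $B_{R\mu}$, and its mean on $B_\mu(y)$ for $y\in B_{R\mu}$, equal $\gamma+O(1/\Gamma)$. So \eqref{Exp} and \eqref{Minimal} give
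\begin{equation}\label{ExpR}
\int_{B_{R\mu}}e^{Q\Gamma|u-\gamma|}\le C_R\,\mu^2\qquad\text{if }R\mu\le10r_* .
\end{equation}
From $\Gamma|\nu'|(B_{2\mu})=1/Q$, \eqref{Mass} and \eqref{CS} we get $\rho(\B\cap B_{2\mu})\ge c$. By \eqref{Small} this forces $\gamma>\Gamma/(2\Lambda)$. Comparing the mean on $B_{R\mu}$ with \eqref{rstar}, we find $\mu=o(r_*)$.

By \eqref{ExpR}, $u\ge\gamma-C/\Gamma$ on at least half of $B_\mu$. Therefore
$$\lambda\gamma^2\mu^2e^{(\gamma-C/\Gamma)^2}\le C\rho(\Sigma)\le C\rho(\B\cap B_{2\mu})\le C\lambda\Gamma^2\mu^2e^{\Lambda^2\Gamma^2}.$$
This gives $\gamma\le2\Lambda\Gamma$, and then $\lambda\gamma^2e^{\gamma^2}\mu^2\le C$. On $\B$ we have $u^2-\gamma^2\le3\Lambda\Gamma|u-\gamma|$, so \eqref{ExpR} yields $c\le\rho(\B\cap B_{2\mu})\le C\lambda\gamma^2e^{\gamma^2}\mu^2$. Finally $V(u)\ge c\mu^2e^{\gamma^2}\ge c/(\lambda\gamma^2)$, and $V(u)$ is bounded.

Let $b=\lim\lambda\gamma^2e^{\gamma^2}\mu^2$. The rescaled function $2\gamma(u-\gamma)$ and its Laplacian are bounded in $L^1_{loc}$, so it converges in $L^1_{loc}$ and a.e. to some $W$. The rescaled density of $\gamma u\sigma$ is $(b+o(1))(u/\gamma)e^{u^2-\gamma^2}$, which tends a.e. to $be^W$. Its restriction to $\B$ is bounded in $L^2_{loc}$ by \eqref{ExpR}. Its restriction to the complement of $\B$ tends to $0$ in $L^1_{loc}$, and so does the density of $\gamma z\sigma$: use \eqref{Mass} on $\{u>t_l\}$, and the bound $e^{u^2}\le e^{o(\Gamma^2)}$ elsewhere. The term $hu$ disappears in the limit. Hence $\Delta W=2be^W$ with $e^W\in L^2_{loc}$, so $W$ is smooth. By Fatou's lemma $b\int e^W\le\liminf\rho(\Sigma)$, and \eqref{Bubble} applies.
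\end{proof}

Since $c\gamma^{-2}\le\lambda\le C$, Step \ref{St1} gives
\begin{equation}\label{LogMu}
2\ln(1/\mu)=\gamma^2+O(\ln\gamma).
\end{equation}
So the potential of the bubble alone accounts for the whole height $\gamma$, to leading order. This leaves no room for other mass nearby.

\begin{Step}\label{St2}
We have $\displaystyle\lim_{R\to\infty}\limsup\ \Gamma\,|\nu'|\big(B_{20r_*}\setminus B_{R\mu}\big)=0$.
\end{Step}

\begin{proof}
We have $\gamma=\int G_{x,\mu}(u-z)\,d\sigma$ with $G_{x,\mu}\ge0$. By \eqref{CS}, \eqref{Weight}, \eqref{Gmean} and \eqref{LogMu}, the term containing $z$ is $O(\delta\gamma)$. Hence, for fixed $R$,
$$(1+o(1))\gamma\ \ge\ \frac{\gamma^2}{4\pi}\int_{B_{R\mu}}u\,d\sigma+\frac{a\Gamma^2}{2\pi}\int_{B_{20r_*}\setminus B_{R\mu}}u\,d\sigma .$$
By Step \ref{St1}, $\lim\gamma\int_{B_{R\mu}}u\,d\sigma$ tends to $4\pi$ as $R\to\infty$. We conclude with \eqref{Mass}.
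\end{proof}

\begin{Step}\label{St3}
The estimate in Theorem \ref{ThmDec}\,\emph{(c)} holds on $\B\cap B_{4r_*}$, for $x,\mu,\gamma$.
\end{Step}

\begin{proof}
Fix $\varepsilon=\min\{1/(2\Lambda Q),a/(8\Lambda^2)\}$. By Steps \ref{St1} and \ref{St2}, there is a fixed $R\ge1$ such that eventually
$$\nu'(B_{R\mu})\ge\frac{4\pi-\varepsilon}\gamma,\qquad|\nu'|(B_{20r_*}\setminus B_{R\mu})\le\frac\varepsilon\gamma .$$
Let $r=2^k\mu\le8r_*$ and $\ell=\ln(r/\mu)$. Put $T_r=B_r\setminus B_{r/2}$ for $k\ge1$, and $T_\mu=B_\mu$. By \eqref{Gmean}, up to bounded terms, $G_{x,r}-G_{x,\mu}$ equals $-\ell/(2\pi)$ on $B_{R\mu}$, lies in $[-\ell/(2\pi),0]$ on $B_{20r_*}$, and vanishes elsewhere. Therefore
\begin{equation}\label{Slope}
u_{x,r}\le U+\frac C\gamma,\quad\text{where }U:=\gamma-\frac{(2-\varepsilon)\ell}\gamma,\qquad\text{and}\quad|u_{x,r}-\gamma|\le\frac{C(1+\ell)}\gamma .
\end{equation}
We also have
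\begin{equation}\label{ExpT}
\int_{T_r}e^{Q\Gamma|u-u_{x,r}|}\le Cr^2 .
\end{equation}
For $r\le4R\mu$ this follows from \eqref{ExpR}. For larger $r$ and $y\in T_r$, the ball $B_{R\mu}$ contributes $O(1/\Gamma)$ to \eqref{Osc}. The remaining mass in $B_{2r}$ is at most $1/(Q\Gamma)$, and \eqref{Jensen} applies.

On $\B$ we have $u^2\le U^2+2\Lambda\Gamma(u-U)_+$. So on $\B\cap T_r$ the density of $\rho$ is at most
$$Cr^{-2}e^{2\ell+U^2-\gamma^2}e^{2\Lambda\Gamma|u-u_{x,r}|}.$$
By \eqref{LogMu}, $\ell\le\gamma^2/2-a\Gamma^2+O(\ln\gamma)$. Hence
$$2\ell+U^2-\gamma^2\le\ell\Big(-2+2\varepsilon+\frac{4\ell}{\gamma^2}\Big)\le-\frac{a}{2\Lambda^2}\,\ell .$$
With \eqref{ExpT} and the Cauchy-Schwarz inequality, we obtain for any function $\phi$
$$\int_{\B\cap T_r}\phi^2d\rho\le Ce^{-c\ell}\Big(r^{-2}\int_{T_r}\phi^4\Big)^{1/2}.$$
For the function in (c) the last factor is at most $C(1+\ell)^2$, by \eqref{Slope} and \eqref{ExpT}. Summing over $k$ ends the proof.
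\end{proof}

\subsection{Conclusion of the proof of Theorem \ref{ThmDec}}
We first select the bubbles of a band $\B$. Given $x_1,\dots,x_{i-1}$, let $x_i$ minimize $\mu(\cdot)$ on $\Sigma\setminus\bigcup_{k<i}B_{4r_*}(x_k)$. We stop if this minimum is $r_*$. Otherwise $B_{2r_*}(x_i)$ has $|\nu'|$-mass at least $1/(Q\Gamma)$, and Step \ref{St2} for the earlier points gives $d(x_i,x_k)\ge18r_*$ for $k<i$. So $x_i$ satisfies \eqref{Minimal}. By \eqref{Mass} the process ends after a bounded number of steps. Put
$$\mu_i=\mu(x_i),\qquad\Omega_i=\B\cap B_{4r_*}(x_i).$$
The complement of the balls $B_{4r_*}(x_i)$ is covered by $O(r_*^{-2})$ balls $B_{r_*}(x)$ with $\mu(x)=r_*$. By \eqref{rstar}, \eqref{Exp} and \eqref{Small},
\begin{equation}\label{Left}
\rho\Big(\B\setminus\bigcup_i\Omega_i\Big)\le Ce^{-\Gamma^2}.
\end{equation}
Since $\Gamma$ is heavy, \eqref{Mass} and \eqref{CS} give $\rho(\B)\ge c$. So each band contains at least one bubble.

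Now collect the bubbles of all bands, and let $N$ be their number. If $L=0$, put $N=0$, $S_0=\Sigma$ and $v=u$. Properties (b)--(d) follow from Steps \ref{St1}--\ref{St3} and \eqref{Mass}. The bounds on $e^{u^2}\mathbf 1_{S_0}$, $\sigma$, $u-v$ and $\rho(S_*)$ in (a) follow from \eqref{Gap}, \eqref{SigmaHigh}, \eqref{Mass} and \eqref{Left}. By H\"older's inequality,
\begin{equation}\label{ErrLow}
\|\lambda ze^{u^2}\mathbf 1_{S_0}\|_{L^{4/3}}\le C\delta\sqrt\lambda .
\end{equation}
Thus $v$ is bounded in $W^{2,4/3}$, and it converges in $H^1$ and uniformly to $u_\infty$. The equation for $u_\infty$ follows by a.e. convergence and the $L^{10}$ bound. Then $u_\infty$ is smooth, and zero or positive by the maximum principle.

Finally, $\|u\|^2-\|v\|^2=\int_{\Sigma\setminus S_0}(u+v)\,d\nu$. By \eqref{CS}, (a) and (c),
\begin{equation}\label{Energy}
\begin{gathered}
\|u\|^2=\|v\|^2+\sum_i\int(u+v)\,d\nu_i+O(e^{-\Gamma_1/2}),\\
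\int u\,d\nu_i=\gamma_im_i+O(\gamma_i^{-2}).
\end{gathered}
\end{equation}
Since $|\nu_i|(\Sigma)\le C/\gamma_i$, this proves \eqref{Quant}.\qed

\section{A \L ojasiewicz inequality in the presence of bubbles}\label{SLoj}
We keep the notation of Theorem \ref{ThmDec}, with $v=u$ and $1/\Gamma_1=0$ if $N=0$.

\begin{thm}\label{ThmLoj}
Assume that $u_\infty\not\equiv0$, and set $\beta_\infty=\lim\|u\|^2$ and $V_\infty=V(u_\infty)$. Then $V(u)\to V_\infty$, and there are $\theta\in(0,1)$ and $c,C>0$ such that eventually
\begin{equation}\label{Loj}
\|u\|^2-\beta_\infty-\lambda\big(V(u)-V_\infty\big)+\frac c{\Gamma_1}\le C\big(\delta+|V(u)-V_\infty|\big)^{1+\theta}.
\end{equation}
\end{thm}

We begin with the interaction between bubbles. Let $\alpha_i$ be either $\nu_i$ or the normalized area measure of $B_{\mu_i}(x_i)$. Put $M_i=1/\gamma_i$ in the first case and $M_i=1$ in the second. By (c) and \eqref{CS}, in both cases
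$$\int\Big(\ln\Big(2+\frac{d(x_i,\cdot)}{\mu_i}\Big)+\ln^+\frac{\mu_i}{d(y,\cdot)}\Big)d|\alpha_i|\le CM_i\qquad\text{for all }y .$$
Given $i,k$, let $\bar\mu=\max\{\mu_i,\mu_k\}$ and $c_{ik}=-\frac1{2\pi}\ln\max\{\bar\mu,d(x_i,x_k)\}\ge-C$. By the triangle inequality,
$$|G(x,y)-c_{ik}|\le C+\ln^+\frac{\bar\mu}{d(x,y)}+\ln\Big(1+\frac{d(x,x_i)}{\mu_i}\Big)+\ln\Big(1+\frac{d(y,x_k)}{\mu_k}\Big).$$
We integrate the first logarithm starting with the measure of the larger scale, and obtain
\begin{equation}\label{Inter}
\iint G\,d\alpha_i\,d\alpha_k=c_{ik}\,\alpha_i(\Sigma)\,\alpha_k(\Sigma)+O(M_iM_k).
\end{equation}

\begin{lem}\label{LemHeight}
Whatever $u_\infty$ is, for each $i$ we have
$$\gamma_i\ge v(x_i)+\frac{m_i}{2\pi}\ln\frac1{\mu_i}-\frac C{\Gamma_1}-C\gamma_ie^{-\Gamma_1/4}.$$
\end{lem}

\begin{proof}
We split $\gamma_i=\int G_{x_i,\mu_i}d\nu$ according to the partition. The set $S_0$ gives $v(x_i)+O(\mu_i^{1/2})$. By \eqref{Inter}, $\Omega_k$ gives $c_{ik}m_k+O(1/\gamma_k)$. This is at least $-C/\Gamma_1$ because $m_k>0$, and $c_{ii}=\frac1{2\pi}\ln(1/\mu_i)$. On $S_*$ we drop the positive measure $u\sigma$. By \eqref{CS}, \eqref{Weight} and \eqref{Gmean}, what remains is at most $C\gamma_i\rho(S_*)^{1/4}$ in absolute value.
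\end{proof}

\begin{proof}[Proof of Theorem \ref{ThmLoj}]
Here $u_\infty>0$ and $\lambda_\infty>0$. If $N\ge1$, we first compare the energy and the volume of $u$ with those of $v$.

By (b) we have $2\ln(1/\mu_i)\ge\gamma_i^2$ eventually. So Lemma \ref{LemHeight} gives
$$m_i\le4\pi\gamma_i^{-2}\big(\gamma_i-v(x_i)+o(1)+C\gamma_ie^{-\Gamma_1/4}\big).$$
After multiplication by $\gamma_i+v(x_i)$ the terms linear in $v(x_i)$ cancel, and $m_i(\gamma_i+v(x_i))\le4\pi+o(1/\Gamma_1)$. Since $\int v\,d\nu_i=m_iv(x_i)+o(1/\Gamma_1)$, \eqref{Energy} yields
\begin{equation}\label{E1}
\|u\|^2\le\|v\|^2+4\pi N+o(1/\Gamma_1).
\end{equation}
Next, $G(ve^{v^2})\to u_\infty/\lambda_\infty$ uniformly. By convexity of $t\mapsto e^{t^2}$,
\begin{equation}\label{E2}
\begin{split}
V(u)-V(v)&\ge2\int_\Sigma ve^{v^2}(u-v)=2\int_{\Sigma\setminus S_0}G(ve^{v^2})\,d\nu\\
&=\frac2{\lambda_\infty}\sum_im_iu_\infty(x_i)+o\Big(\frac1{\Gamma_1}\Big)\ge\frac c{\Gamma_1}.
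\end{split}
\end{equation}
This is where the positivity of $u_\infty$ gives a gain.

On $S_0$, both $|e^{u^2}-e^{v^2}|$ and $|ue^{u^2}-ve^{v^2}|$ are at most $Ce^{2u^2}|u-v|$. Also $\int_{\Sigma\setminus S_0}e^{u^2}\le C\Gamma_1^{-2}$ by (a), and $|\Sigma\setminus S_0|\le Ce^{-c\Gamma_1}$ by \eqref{MT}. With (a) and \eqref{ErrLow}, we get
\begin{equation}\label{E3}
|V(u)-V(v)|\le\frac C{\Gamma_1},\qquad\|Pv-\lambda ve^{v^2}\|_{L^{4/3}}\le C\Big(\delta+\frac1{\Gamma_1}\Big).
\end{equation}
This also holds for $N=0$. In particular $V(u)\to V_\infty$.

Now consider, on $H^1\times\R$,
$$\mathcal L(\phi,\tau)=\|\phi\|^2-\tau\big(V(\phi)-V_\infty\big).$$
The point $(u_\infty,\lambda_\infty)$ is critical. For complex $\phi$ we have $|e^{(u_\infty+\phi)^2}|\le Ce^{2|\phi|^2}$. So by \eqref{MT}, $V$ extends to a bounded holomorphic function near $u_\infty$, and $\mathcal L$ is analytic. Its Hessian is a compact perturbation of twice the identity, hence Fredholm. Since $(v,\lambda)\to(u_\infty,\lambda_\infty)$ in $H^1\times\R$, the \L ojasiewicz-Simon inequality and \eqref{E3} give
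$$\|v\|^2-\|u_\infty\|^2-\lambda\big(V(v)-V_\infty\big)\le C\Big(\delta+|V(u)-V_\infty|+\frac1{\Gamma_1}\Big)^{1+\theta}.$$
For $N=0$ this is \eqref{Loj}. For $N\ge1$ we insert \eqref{Quant}, \eqref{E1} and \eqref{E2}. The gain in \eqref{E2} absorbs both $o(1/\Gamma_1)$ and $\Gamma_1^{-1-\theta}$.
\end{proof}

\section{Energy estimates when the weak limit vanishes}\label{SZero}
This section is only needed for Theorem \ref{ThmThreshold}. We assume that $u_\infty\equiv0$ and $V(u)\to V_\infty>|\Sigma|$, so that $N\ge1$. Set
$$A_i=\int_{\Omega_i}e^{u^2},\qquad I=\{i:\ \gamma_i\approx\Gamma_1\}.$$
For $i\notin I$ we have $\gamma_i/\Gamma_1\to\infty$.

\begin{prop}\label{PropExp}
We have $\lambda\approx\Gamma_1^{-2}$, $\ \sum_iA_i\to V_\infty-|\Sigma|$, and
\begin{equation}\label{Expansion}
\|u\|^2\le4\pi N+\sum_{i\in I}\frac{4\pi}{\gamma_i^2}\Big(\ln\frac{A_i}{\pi e^{1+H(x_i)}}+o(1)\Big).
\end{equation}
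If $N=1$, then \eqref{Expansion} is an equality.
\end{prop}

\begin{proof}
By (a), $\int_{S_0}e^{u^2}\to|\Sigma|$. So $\sigma(\Sigma\setminus S_0)/\lambda\to V_\infty-|\Sigma|>0$, and (a), (b) give $\lambda\approx\Gamma_1^{-2}$. The limit of $\sum A_i$ follows, and $A_i\approx1$ for $i\in I$. By \eqref{ErrLow}, $\|v\|_{W^{2,4/3}}\le C(\lambda+\delta\sqrt\lambda)=o(1/\Gamma_1)$. Hence \eqref{Energy} becomes
\begin{equation}\label{SumE}
\|u\|^2=\sum_iE_i+o(\Gamma_1^{-2}),\qquad E_i:=\int u\,d\nu_i .
\end{equation}
If $i\notin I$, then $2\ln(1/\mu_i)\ge\gamma_i^2$, and Lemma \ref{LemHeight} gives $E_i\le4\pi+o(\Gamma_1^{-2})$.

Let $i\in I$ and $J_{ik}=\iint G\,d\nu_id\nu_k$. By \eqref{CS} and \eqref{Weight}, $\nu_i$ is bounded in $H^{-1}$ and $\nu|_{S_*}$ is $O(e^{-\Gamma_1/4})$ in $H^{-1}$. So $E_i=\sum_kJ_{ik}+o(\Gamma_1^{-2})$. For $k\ne i$ we claim that $J_{ik}\ge-o(\Gamma_1^{-2})$. If $k\notin I$ or $c_{ik}\to\infty$, this follows from \eqref{Inter}. Otherwise $G$ is bounded and positive on $\Omega_i\times\Omega_k$, and the negative parts of $\nu_i,\nu_k$ have mass $o(1/\Gamma_1)$. Thus
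\begin{equation}\label{EJ}
E_i\ge J_{ii}-o(\Gamma_1^{-2}),\qquad\text{with equality if }N=1 .
\end{equation}
Let $W_i$ be given by \eqref{Bubble}. For the probability measure $\varpi=e^{W_i}d\xi/\int e^{W_i}$ one computes
$$\int e^{W_i}d\xi=\pi s^2e^w,\qquad\int W_i\,d\varpi=w-2,\qquad\iint\ln|\xi-\xi'|^2d\varpi\,d\varpi=\ln s^2+1 .$$
By (c) and \eqref{CS}, the corresponding integrals against $\nu_i/m_i$ are uniformly integrable. So we may pass to the limit using (d), and we find
\begin{gather*}
A_i=(\pi+o(1))s^2\mu_i^2e^{\gamma_i^2+w},\qquad E_i=m_i\Big(\gamma_i+\frac{w-2+o(1)}{2\gamma_i}\Big),\\
J_{ii}=\frac{m_i^2}{4\pi}\Big(\gamma_i^2+w-\ln\frac{A_i}\pi-1+H(x_i)+o(1)\Big).
\end{gather*}
By \eqref{EJ}, and since $J_{ii}\to4\pi$,
$$E_i\le\frac{E_i^2}{J_{ii}}+o(\gamma_i^{-2})=4\pi+\frac{4\pi}{\gamma_i^2}\Big(\ln\frac{A_i}\pi-1-H(x_i)+o(1)\Big),$$
with equality if $N=1$.
\end{proof}

\begin{lem}\label{LemPoho}
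If moreover $z\equiv0$ and $N=1$, then $\|u\|^2=4\pi+o(\gamma_1^{-2})$.
\end{lem}

\begin{proof}
We drop the index $1$. Let $r=e^{-c\gamma^2}$ be such that $\Omega\subset B_r(x)$. In normal coordinates $y$ at $x$, consider the vector field $X=\chi(|y|/r)\,y$, where $\chi=1$ on $[0,1]$ and $\chi=0$ on $[2,\infty)$. Computing $\int Xu\,d\nu$ in two ways gives the Pohozaev identity
$$-\frac12\int\operatorname{div}X\,d\sigma=\iint K\,d\nu\,d\nu,\qquad K(y,y')=\frac12(X_y+X_{y'})G(y,y').$$
By \eqref{Green}, $K=-\frac1{4\pi}+O(r)$ on $B_r\times B_r$. Everywhere, $|K|\le C\min\{1,r/d(y,y')\}$, and $K=0$ unless one of the two points is in $B_{2r}$. Also $\operatorname{div}X$ is bounded and equals $2+O(r)$ on $B_r$. By (a),
$$\sigma(B_{\sqrt r}\setminus\Omega)\le\rho(S_*)+C|B_{\sqrt r}|^{1/2}\le Ce^{-c\gamma},$$
and by \eqref{CS} the same type of bound holds for $\nu$. Hence $m^2=4\pi\sigma(\Omega)+O(e^{-c\gamma})$. Since $m=\int_\Omega u\,d\sigma$ and $\sigma(\Omega)\approx\gamma^{-2}$,
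$$E_1=\frac{m^2}{\sigma(\Omega)}+\int_\Omega\Big(u-\frac m{\sigma(\Omega)}\Big)^2d\sigma=4\pi+O(\gamma^{-4}).$$
Here the variance is at most $\int_\Omega(u-\gamma)^2d\sigma$, which is $O(\gamma^{-4})$ by (c). We conclude with \eqref{SumE}.
\end{proof}

\section{Estimates along the flow}\label{SFlow}
Local existence and uniqueness for \eqref{Flow}--\eqref{Lambda} are standard; see \cite{LRS}. Let $u$ be a maximal solution, defined on $[0,T)$. In case (E) we assume that $V$ is bounded. Put
$$z=\frac{\partial_tu}\lambda,\qquad\varepsilon^2=\int_\Sigma(\partial_tu)^2e^{u^2},\qquad\delta^2=\frac{\varepsilon^2}\lambda,\qquad M(t)=\max_\Sigma u(t).$$
Then $Pu=\lambda e^{u^2}(u-z)$, and $\delta$ is as in \eqref{Hyp}. Testing \eqref{Flow} with $\partial_tu$ and with $u$ gives
\begin{equation}\label{Id}
\varepsilon^2=-\tfrac12(\|u\|^2)'+\tfrac\lambda2V(u)',\qquad\lambda\int_\Sigma u^2e^{u^2}=\|u\|^2+\tfrac12V(u)' .
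\end{equation}
To treat both flows together, we set
\begin{align*}
\D(t)&=\|u(t)\|^2-\lim_{s\to T}\|u(s)\|^2,&\eta&=\varepsilon&&\text{in case (V)},\\
\D(t)&=\lim_{s\to T}V(u(s))-V(u(t)),&\eta&=\delta&&\text{in case (E)}.
\end{align*}
Then $\D\ge0$ and $\D'=-2\eta^2$. Since $\int u^2e^{u^2}\ge V(u)-|\Sigma|\ge c$, \eqref{Id} gives
\begin{equation}\label{Basic}
\int_0^T\eta^2dt<\infty,\qquad\lambda\le C\lambda\int_\Sigma u^2e^{u^2}\le C(1+\eta^2),\qquad\varepsilon\le C(\eta+\eta^2).
\end{equation}
By the maximum principle,
\begin{equation}\label{Max}
M(t)\le M(s)\exp\int_s^t\lambda\qquad\text{for }s\le t .
\end{equation}

As long as $u$ is bounded, all its derivatives are bounded on time intervals away from $0$. Indeed, on a unit interval starting at $s$, the function $\tilde u=u\exp(-\int_s^t\lambda)$ solves the uniformly parabolic equation $\partial_t\tilde u+e^{-u^2}P\tilde u=0$. By \eqref{Basic}, $\int_0^t\lambda$ is uniformly continuous. So the Krylov-Safonov estimate gives a modulus of continuity for $u$, and the $W^{2,1}_q$ estimates apply for all $q<\infty$. Then $\lambda$ is bounded in $L^q$ in time by \eqref{Lambda}, and Schauder theory completes the bootstrap \cite{Lieb}. In view of \eqref{Basic} and \eqref{Max}, we get $T=\infty$.

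\begin{lem}\label{LemLoj}
For each $\kappa>0$ there are $\theta\in(0,1)$, $C$ and $t_0$ such that $\D(t)\le C\eta(t)^{1+\theta}$ whenever $t\ge t_0$ and $\|u(t)\|_{L^2}\ge\kappa$.
\end{lem}

\begin{proof}
Otherwise there are $t_j\to\infty$ with $\|u(t_j)\|_{L^2}\ge\kappa$ and $\D(t_j)>j\,\eta(t_j)^{1+1/j}$. Then $\eta\to0$ along $t_j$, so $\lambda$ is bounded and $\varepsilon\to0$. By \eqref{Flow} and the Cauchy-Schwarz inequality,
$$\kappa\le C\|Pu\|_{L^1}\le CV(u)^{1/2}\Big(\lambda\Big(\int_\Sigma u^2e^{u^2}\Big)^{1/2}+\varepsilon\Big)\le C(\sqrt\lambda+\varepsilon).$$
Hence $\lambda\approx1$ and $\delta\approx\eta$. So $u(t_j)$ satisfies \eqref{Hyp}, with $u_\infty\not\equiv0$. In case (V), \eqref{Loj} gives $\D\le C\delta^{1+\theta}$. In case (E) it gives $\lambda\D\le C(\delta+\D)^{1+\theta}$, and again $\D\le C\delta^{1+\theta}$ because $\D\to0$. This contradicts the choice of $t_j$.
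\end{proof}

\begin{prop}\label{PropLength}
If $\|u(t)\|_{L^2}$ does not tend to $0$, then $\int_0^\infty\eta\,dt<\infty$, and $u(t)$ converges in $L^2$ to a nonzero function.
\end{prop}

\begin{proof}
Let $\|u(t_j)\|_{L^2}\ge2\kappa$ with $t_j\to\infty$. We may assume $\D>0$, since $u$ is stationary once $\D$ vanishes. Put $\alpha=\theta/(1+\theta)$, with $\theta$ from Lemma \ref{LemLoj}. For $j$ large, and as long as $\|u\|_{L^2}\ge\kappa$ on $[t_j,t]$, we have $-(\D^\alpha)'=2\alpha\D^{\alpha-1}\eta^2\ge c\eta$. Since $\|\partial_tu\|_{L^2}\le\varepsilon$,
$$\int_{t_j}^t\|\partial_tu\|_{L^2}\le C\int_{t_j}^t(\eta+\eta^2)\le C\big(\D(t_j)^\alpha+\D(t_j)\big)<\kappa .$$
So $\|u\|_{L^2}$ never reaches $\kappa$, and the estimate holds for all $t\ge t_j$.
\end{proof}

\begin{prop}\label{PropBound}
If $\int_0^\infty\eta\,dt<\infty$, then $u$ is bounded.
\end{prop}

\begin{proof}
Let $Y=\int e^{2u^2}$ and $w=e^{u^2/2}$. We first show that
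\begin{equation}\label{Y}
Y'\le C(\eta+\eta^2)(1+M^2)\,Y .
\end{equation}
Testing \eqref{Flow} with $4ue^{u^2}$ gives
\begin{equation}\label{Y2}
Y'+8\int_\Sigma|\nabla w|^2\le4\lambda M^2Y .
\end{equation}
If $\eta\ge1$, then $\lambda\le C\eta^2$ and \eqref{Y} follows. If $\eta\le1$, then $\lambda\le C$ and $\varepsilon\le C\eta$, and we may assume $Y'\ge0$. In that case \eqref{Y2} gives $\|w\|^2\le C(1+M^2)Y$. The embedding $W^{1,1}\subset L^2$, applied to $w^3$, gives $\int w^6\le C\|w\|^2\int w^4\le C(1+M^2)Y^2$. Therefore
$$Y'=4\int_\Sigma uw^3\cdot w\,\partial_tu\le4M\varepsilon\Big(\int_\Sigma w^6\Big)^{1/2}\le C\eta(1+M^2)Y ,$$
which proves \eqref{Y}.

At a time when $\eta\le1$, \eqref{Flow} and H\"older's inequality give $\|Pu\|_{L^{4/3}}\le CY^{3/4}+\varepsilon Y^{1/4}$. So $\|u\|_{C^{1/2}}\le C(1+Y)$, and by \eqref{Mean}
$$M\le C\sqrt{\ln(1/r)}+Cr^{1/2}(1+Y)\qquad\text{for all }r\le1/2 .$$
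Choosing $r=(e+Y)^{-2}$, as in \cite{BW}, we get $M^2\le C\ln(e+Y)$ at such times.

Let $Z(t)=\sup_{s\le t}\ln(e+Y(s))$. For $t$ large, the interval $[t-1,t]$ contains a time when $\eta\le1$, and $\int_{t-1}^t\lambda\le C$. So \eqref{Max} gives $M(t)^2\le CZ(t)$ for all $t\ge t_0$. By \eqref{Y},
$$Z(t)\le Z(t_0)+C\int_{t_0}^t(\eta+\eta^2)Z\,ds .$$
By Gronwall's lemma $Z$ is bounded, and hence so is $M$.
\end{proof}

\section{The boundary estimate on planar domains}\label{SDom}
We use moving planes, combined with an inversion as in \cite{FLN}. Recall that $\Delta$ is nonnegative, so superharmonic means $\Delta u\ge0$.

\begin{lem}\label{LemBdry}
In the setting of Theorem \ref{ThmDomain}, there are $t_0>0$ and a neighborhood of $\partial\Omega$ on which $u(t)\le C$ for all $t\ge t_0$.
\end{lem}

\begin{proof}
Assume first that $\Omega$ is convex, and fix $t_0>0$. For a unit vector $e$ let $s_e=\max_{\overline\Omega}x\cdot e$. If $\Omega$ satisfies the interior disk condition with radius $r_0$, the outer normal $n$ at $y\in\partial\Omega$ satisfies $r_0(1-n\cdot e)\le s_e-y\cdot e$. So, by the Hopf lemma, there is $\kappa>0$ such that on $\{x\cdot e>s_e-2\kappa\}$ all normals are close to $e$ and $\partial_eu(t_0)<0$.

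For $s\in(s_e-\kappa,s_e)$, the reflection $x\mapsto x^s$ across $\{x\cdot e=s\}$ then maps the cap $\Omega\cap\{x\cdot e>s\}$ into $\Omega$. The function $u(x^s,t)$ solves the same equation as $u$ and dominates $u$ on the parabolic boundary of the cap. By the comparison principle it dominates $u$ in the cap for all $t\ge t_0$. Consequently, for $x$ near $\partial\Omega$, we have $u(x,t)\le u(x-re,t)$ for all $r\in(0,\kappa)$ and all $e$ in an arc of fixed length around the nearest normal. Averaging gives $u(x,t)\le C\|u(t)\|_{L^1}\le C$.

Now let $\Omega$ be arbitrary and $\Delta u(t_0)\ge0$. The function $q=\Delta u$ vanishes on $\partial\Omega$ and solves $\partial_tq+\Delta(e^{-u^2}q)=\lambda q$. Hence $\Delta u\ge0$ for all $t\ge t_0$. Fix $x_0\in\partial\Omega$. After a similarity, which only multiplies $\Delta$ by a constant, the unit disk is an exterior disk at $x_0$. The function $\hat u(y)=u(y/|y|^2)$ is superharmonic on a domain inside the unit disk, tangent to the circle at $x_0$, and it solves
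$$\partial_t\hat u+|y|^4e^{-\hat u^2}\Delta\hat u=\lambda\hat u .$$
For $e$ near $x_0$ and $s$ near $1$, the caps $\{y\cdot e>s\}$ lie in a small neighborhood of $x_0$, where $\partial_e\hat u(t_0)<0$, and their reflections stay in the domain. On these caps $|y^s|\le|y|$. Since $\Delta\hat u\ge0$, the function $\hat u(y^s,t)$ is a supersolution. The previous argument then bounds $u$ near $x_0$, and we cover $\partial\Omega$ by finitely many such neighborhoods.
\end{proof}

\section*{Conclusion of the proofs of Theorems \ref{ThmV}--\ref{ThmDomain}}
\begin{proof}[Proof of Theorems \ref{ThmV} and \ref{ThmE}]
Global existence was proved in Section \ref{SFlow}. Suppose that $\|u(t)\|_{L^2}$ does not tend to $0$. By Propositions \ref{PropLength} and \ref{PropBound}, $u$ is bounded and converges in $L^2$ to some $u_\infty\not\equiv0$. All derivatives of $u$ are then bounded, so the convergence holds in $C^\infty$. By \eqref{Lambda} and \eqref{Flow}, $\lambda$ and $\partial_tu$ converge too, and the limit of $\partial_tu$ must be $0$. Thus $u_\infty$ solves \eqref{EL}.

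Suppose now that $u(t)\to0$ in $L^2$, so that $u(t)\rightharpoonup0$ in $H^1$. For each fixed $K$ we have $\int_{\{u\le K\}}e^{u^2}\to|\Sigma|$, whereas $V(u(t))\ge V(u(0))>|\Sigma|$. Hence $M(t)\to\infty$ and $\int u^2e^{u^2}\to\infty$. In case (V) this gives $\lambda\to0$.

There are times $t_j\to\infty$ with $\delta(t_j)\to0$. In case (E) this follows from $\int\delta^2dt<\infty$. In case (V) it follows from $\int\lambda\delta^2dt<\infty$, because $\int\lambda\,dt=\infty$ by \eqref{Max}. By \eqref{Basic}, the sequence $u(t_j)$ satisfies \eqref{Hyp}. Theorem \ref{ThmDec} gives $\|u(t_j)\|^2\to4\pi N$, with $N\ge1$ since $M(t_j)\to\infty$. The energy is monotone in case (V) and constant in case (E), so both theorems follow.
\end{proof}

\begin{proof}[Proof of Theorem \ref{ThmThreshold}]
(a) Suppose that case (ii) occurs, and apply Proposition \ref{PropExp} to the sequence $u(t_j)$ above. Since $A_i\le V_0-|\Sigma|+o(1)$ and $V_0<V_-$, every logarithm in \eqref{Expansion} is less than $-c$. So $\|u(t_j)\|^2<4\pi N$ for large $j$. This is impossible, because the energy decreases to $4\pi N$.

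(b) By \eqref{MT} and approximation, there are smooth positive functions of energy less than $4\pi+\kappa$ and volume larger than $V_0$. A suitable multiple of such a function is an admissible datum.

Suppose that, for arbitrarily small $\kappa$, some such datum leads to case (i). We obtain a sequence of solutions of \eqref{EL} with volume $V_0$. Their energies tend to $4\pi$, since $V_0>V_+$ forces them to exceed $4\pi$. This sequence satisfies \eqref{Hyp} with $z=0$. If $N=0$, its limit has energy $4\pi$ and volume $V_0>V_+$, which is impossible. So \eqref{Quant} gives $N=1$ and $u_\infty\equiv0$. As $A_1\to V_0-|\Sigma|>\pi e^{1+\max H(x)}$, the equality case of Proposition \ref{PropExp} gives $\|u\|^2\ge4\pi+c\gamma_1^{-2}$. This contradicts Lemma \ref{LemPoho}. Hence case (ii) holds for $\kappa$ small, and $N=1$ if $\kappa<4\pi$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{ThmDomain}]
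By Lemma \ref{LemBdry}, there are a constant $C_0$ and a compact set $\mathcal K\subset\Omega$ such that $\{u(t)>C_0\}\subset\mathcal K$ for $t\ge t_0$. The Dirichlet Green's function is positive and has the mapping properties stated in the Preliminaries. The estimates $G=\frac1{2\pi}\ln\frac1d+O(1)$, \eqref{Gmean} and \eqref{Mean} hold when one variable stays in a compact neighborhood of $\mathcal K$. In Sections \ref{SBlow}, \ref{SLoj} and \ref{SFlow}, these estimates are only used near the bands or at a high maximum point of $u$, all of which lie in $\mathcal K$. The positivity of $u_\infty$ is only used at the points $x_i$, and the test functions $\min\{(u-t)_+,t\}$ and $ue^{u^2}$ vanish on $\partial\Omega$. Hence these three sections, and the proof of Theorems \ref{ThmV} and \ref{ThmE}, apply with $H^1_0(\Omega)$ in place of $H^1$.
\end{proof}

\end{document}
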